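\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vc}{\textsc{Vertex Cover}}
\newcommand{\oct}{\textsc{Odd Cycle Transversal}}
\newcommand{\cnf}{\textsc{Min 2CNF Deletion}}
\newcommand{\dsh}{\textsc{Dense Subhypergraph}}
\newcommand{\bex}{\textsc{Bipartite Expansion}}
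\newcommand{\sug}{\textsc{Strong Unique Games}}

\title{Near-Optimal Hardness for the Second-Order Term\\ of Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The best known approximation ratio for \vc{} on $n$-vertex graphs is $2-\Theta(1/\sqrt{\log n})$ [Karakostas, ICALP 2005]. Known hardness results exclude a constant saving below $2$, but leave open how fast the saving must tend to zero. We show that the exponent $1/2$ is optimal. For every $\e>0$, no polynomial time algorithm achieves the ratio
\[
2-\frac{1}{(\log n)^{1/2-\e}},
\]
unless SAT has randomized algorithms with running time $2^{O(n^{\xi})}$ for every $\xi>0$. The same reduction shows that \oct{} and \cnf{} are hard to approximate within $(\log n)^{1/2-\e}$. This nearly matches the $O(\sqrt{\log n})$-approximations of [Agarwal, Charikar, Makarychev, Makarychev, STOC 2005].

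Our reduction uses a connection between vertex deletion problems and small-set vertex expansion, like the one that [Ghoshal, Louis, SODA 2021] used to design algorithms for \sug. Its completeness resembles their rounding scheme. Its soundness is a concentration inequality for product spaces in which a coordinate may be changed only along an edge of a given bipartite expander. The only hardness result we use is Khot's quasi-random PCP.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\vc{} is one of Karp's original NP-complete problems \cite{Karp72}, and it has long been a test case for both approximation algorithms and PCP constructions.

\begin{problem}[\vc]
Given a graph $G$ on $n$ vertices, find a smallest set of vertices that contains an endpoint of every edge.
\end{problem}

The endpoints of a maximal matching give a $2$-approximation, and all later algorithms improve only the second-order term. Bar-Yehuda and Even \cite{BE85} and Monien and Speckenmeyer \cite{MS85} achieved $2-\Theta(\log\log n/\log n)$. Karakostas \cite{Kar09} used the structure theorem of Arora, Rao and Vazirani \cite{ARV09} to achieve $2-\Theta(1/\sqrt{\log n})$, which has been the record since 2005.

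On the other side, Khot and Regev \cite{KR08} showed that the Unique Games Conjecture rules out every constant ratio below $2$. A recent preprint of OpenAI \cite{OAI26a} reaches the same conclusion from $\mathrm{P}\neq\mathrm{NP}$. What remains is the order of the saving:
\begin{center}
\emph{Is $1/\sqrt{\log n}$ essentially the most that an efficient algorithm can save?}
\end{center}
To our knowledge, even the ratio $2-(\log n)^{-0.01}$ had not been excluded under a standard assumption. We answer the question under the following worst-case assumption, which is the one used in \cite{Kho06,AMS11}.

\begin{hypothesis}\label{hyp:subexp}
There is a constant $\xi>0$ such that SAT on inputs of size $n$ has no bounded-error randomized algorithm with running time $2^{O(n^{\xi})}$.
\end{hypothesis}

\subsection{Our results}

The main theorem says that the exponent in Karakostas's bound cannot be lowered.

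\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp:subexp} and fix $\e\in(0,1/2)$. No randomized polynomial time algorithm approximates \vc{} on $n$-vertex graphs within a factor $2-(\log n)^{-1/2+\e}$.
\end{theorem}

It follows from a gap theorem whose YES instances are almost bipartite.

\begin{theorem}\label{thm:gap}
Assume Hypothesis \ref{hyp:subexp}, fix $\e\in(0,1/2)$, and write $\zeta=(\log n)^{-1/2+\e}$. No randomized polynomial time algorithm distinguishes the following two kinds of simple unweighted $n$-vertex graphs.
\begin{itemize}
\item {\bf YES}: There are two disjoint independent sets, each of size at least $(1/2-\zeta)n$.
\item {\bf NO}: Every independent set has size at most $\zeta n$.
\end{itemize}
\end{theorem}

The proofs use neither Unique Games nor the results of \cite{OAI26a}. They leave two things open: whether the factor $(\log n)^{\e}$ can be removed, and whether Hypothesis \ref{hyp:subexp} can be weakened. The hypothesis enters only through the PCP that we start from, since our own reduction is deterministic and runs in quasi-polynomial time (Theorem \ref{thm:red} and Remark \ref{rem:sse}).

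\subsubsection*{Odd cycle transversal and 2CNF deletion}

In \oct{} one removes as few vertices as possible so as to leave a bipartite graph. In \cnf{} one removes as few clauses as possible so as to leave a satisfiable 2CNF formula. Agarwal et al.\ \cite{ACMM05} gave $O(\sqrt{\log n})$-approximations for both, where $n$ counts vertices or variables. The exponent $1/2$ is optimal here too.

\begin{corollary}\label{cor:oct}
Assume Hypothesis \ref{hyp:subexp} and fix $\e\in(0,1/2)$. Neither \oct{} nor \cnf{} has a randomized polynomial time $(\log n)^{1/2-\e}$-approximation.
\end{corollary}

\subsection{Related Work}

\paragraph{Hardness of Vertex Cover.}
NP-hardness was proved for factors below $7/6$ by H{\aa}stad \cite{Has01}, below $1.36$ by Dinur and Safra \cite{DS05}, and below $\sqrt2$ through the $2$-to-$2$ games theorem \cite{KMS23}. Bansal and Khot \cite{BK09} obtained the gap of Theorem \ref{thm:gap} with constant $\zeta$ from the Unique Games Conjecture, a proof of which has been announced in \cite{OAI26b}. The closest result to ours is the factor $2-\zeta$ NP-hardness of \cite{OAI26a} for constant $\zeta$. Its graphs have at least $2^{2^{\Omega(1/\zeta^2)}}$ vertices, so that construction cannot take $\zeta$ below the order of $1/\sqrt{\log\log n}$.

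\paragraph{Second-order terms.}
For graphs of large constant maximum degree $\Delta$, Halperin's ratio $2-(2-o(1))\ln\ln\Delta/\ln\Delta$ \cite{Hal02} is optimal under the Unique Games Conjecture \cite{AKS11}. For general graphs, integrality gaps of $2-O(\sqrt{\log\log n/\log n})$ are known for particular semidefinite relaxations \cite{HMM08}. These do not constrain other algorithms.

\paragraph{Vertex expansion.}
Louis, Raghavendra and Vempala \cite{LRV13} proved degree-dependent hardness for vertex expansion under the Small-Set Expansion Hypothesis \cite{RS10}. Louis and Makarychev \cite{LM16} gave algorithms for the small-set version. Building on both, Ghoshal and Louis \cite{GL21} obtained algorithms and hardness for \sug, including tight bounds for \oct{} in bounded-degree graphs. Hardness within every constant factor has recently been obtained for uniform sparsest cut \cite{OAI26c} and for treewidth \cite{Bon26}.

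\paragraph{Bipartite expansion.}
Khot \cite{Kho06} introduced quasi-random PCPs to rule out approximation schemes for bisection, densest subgraph and bipartite clique. They were applied and extended in \cite{AMS11,KS16,HS26}; in particular, Khot and Saket \cite{KS16} proved hardness for the vertex expansion of bipartite graphs. Algorithms for that problem appear in \cite{CDM17}. Constant gaps like the one in our intermediate Theorem \ref{thm:amplify} were derived earlier from a variant of the Unique Games Conjecture \cite{BK09} and from the Small-Set Expansion Hypothesis \cite{Man18}.

\section{Overview}

\subsection{From small non-expanding sets to large independent sets}\label{sec:ov-list}

Ghoshal and Louis \cite{GL21} observe that a partial labeling which violates no constraint corresponds to a set with small vertex boundary in the label extended graph. Their algorithm, which adapts \cite{CMM06} to vertex deletion, assembles such a labeling from many small pieces. It samples a sequence of small sets with small vertex boundary, discards the boundaries, and lets the first set that reaches a vertex decide its label. Once the boundaries are gone, different pieces cannot conflict.

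The honest strategy of our reduction resembles this procedure. Take a bipartite graph, and call its left vertices \emph{items} and its right vertices \emph{guards}. Suppose it hides a set $U$ of items of measure about $1/M$ whose neighborhood $N(U)$ has small measure $q$. A vertex of our new graph is a list of $M$ signed items, together with $T$ guards. Two vertices are \emph{compatible} if, wherever their lists differ, the item of each is adjacent to some guard of the other.

Discard every vertex that has a guard in $N(U)$, and label each remaining vertex by the sign of its first item from $U$. Two compatible survivors differ only in items outside $U$, so they get the same label. Now join $u$ and $v$ by an edge if $u$ is compatible with the vertex obtained by flipping all signs of $v$. This antipodal step is familiar from Borsuk graphs and from \cite{FR87}. Both label classes are independent sets, and the discarded vertices have measure at most $Tq$.

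\subsection{Soundness}

Let $\mu$ denote the uniform measure. Any set $U$ of items suggests a way to cheat: label a vertex by the majority sign among its items from $U$. The typical margin of this vote is $\sqrt{M\mu(U)}$, and about $T\mu(N(U))$ guards are available to upset it. So we want
\begin{equation}\label{eq:informal}
T\,\mu(N(U))\gg 1+\sqrt{M\mu(U)}
\end{equation}
for every $U$ that is large enough to show up in a list. Our main technical result, Theorem \ref{thm:list}, is that this condition suffices up to logarithmic factors. If it holds, then \emph{any} two sets of non-negligible measure contain a compatible pair.

For the proof, we draw one list from each set using Marton's coupling \cite{Mar86}. The two lists then differ in about $\sqrt M$ places, and the differing items are well spread. Next we choose the guards of each vertex, a block at a time, so that they are adjacent to the differing items of the other. We allow only blocks that barely lower the chance of staying inside the given set. The items that require a long block form a set with a small neighborhood, and \eqref{eq:informal} shows that the coupling rarely produces them.

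\subsection{The chain of reductions}

The new graph has roughly $2^M$ vertices. To reach the exponent $1/2$ we therefore need $T\approx\sqrt M$ and $q\approx1/M$. In other words, the hidden set must hardly expand in the YES case, while every comparable set must expand enormously in the NO case. We get there in three steps.

\paragraph{\dsh{} to \bex.}
The quantity $\min_U\mu(N(U))/\sqrt{\mu(U)}$ is multiplicative under graph products. We convert Khot's PCP into a constant gap, barely larger than $1$, for this quantity.

\paragraph{A small gap to a large gap.}
A constant number of products makes room for \eqref{eq:informal}, and we apply the construction of Section \ref{sec:ov-list} with constant $M$ and $T$. The compatibility relation is a new instance of bipartite expansion. In the YES case a set of measure nearly $1/2$ hardly expands. In the NO case every set of small constant measure reaches almost everything.

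\paragraph{\bex{} to \vc.}
A product of about $\log M$ copies of this instance has the extreme parameters described above. A second application of the same construction finishes the proof.

\paragraph{Comparison with \cite{GL21}.}
The correspondence between vertex deletion and small-set vertex expansion, and the rule ``discard the boundaries and let the first set decide'', have counterparts in \cite{GL21}. Our guards also resemble the light boundary states of the Markov chain gadgets in \cite{LRV13,GL21}. The hardness proofs in those papers use long codes and the invariance principle, and they give bounds in terms of the degree. Our bound is in terms of the number of vertices, so we cannot afford long codes. The product inequality and the coupling argument take their place.

\section{Preliminaries}

We write $\log$ for the base-$2$ logarithm and $\ln$ for the natural one. The symbol $\mu$ denotes the uniform probability measure on whichever finite set is under discussion. For a sequence $x$ we write $x_{<i}=(x_1,\dots,x_{i-1})$, and we define $x_{\le i}$ and $x_{>i}$ similarly.

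In a bipartite graph $H=(X,S,E)$, the elements of $X$ are \emph{items} and those of $S$ are \emph{guards}. A guard \emph{watches} the items adjacent to it, and it is \emph{universal} if it watches all items. For $U\subseteq X$, let $N(U)$ be the set of guards that watch some item of $U$. We twice describe guards with rational weights. This means that each guard is replaced by a number of copies proportional to its weight. In both cases the size stays polynomial.

\subsection{Notions of Expansion}

\begin{definition}
A \emph{$(p,q)$-set} of $H$ is a set $U\subseteq X$ with $\mu(U)\ge p$ and $\mu(N(U))\le q$. For $c>0$ and $\kappa\in(0,1]$, the graph $H$ is a \emph{$(c,\kappa)$-expander} if $\mu(N(U))\ge c\,\mu(U)^{\kappa}$ for all $U\subseteq X$.
\end{definition}

The product $H^t$ has item set $X^t$ and guard set $S^t$. In it, $(s_1,\dots,s_t)$ watches $(x_1,\dots,x_t)$ if $s_j$ watches $x_j$ for every $j$. The following lemma is proved in Appendix \ref{app:product}.

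\begin{lemma}\label{lem:product}
If $H$ has a $(p,q)$-set, then $H^t$ has a $(p^t,q^t)$-set. If $H$ is a $(c,\kappa)$-expander, then $H^t$ is a $(c^t,\kappa)$-expander.
\end{lemma}

\subsection{Problem Definitions}

The reduction passes through two promise problems. All their parameters are constants.

\begin{problem}[$(p,q;c,\kappa)$-\bex]
Given a bipartite graph $H$, decide which of the following holds.
\begin{itemize}
\item {\bf YES}: $H$ has a $(p,q)$-set.
\item {\bf NO}: $H$ is a $(c,\kappa)$-expander.
\end{itemize}
\end{problem}

\begin{problem}[$(d,\sigma,p)$-\dsh]
Here $d$ is a positive integer and $\sigma,p\in(0,1)$ are rational. The input is a vertex set $\Pi$, with $\sigma|\Pi|$ an integer, and a nonempty multiset of hyperedges of size at most $d$. Decide which of the following holds.
\begin{itemize}
\item {\bf YES}: Some set of $\sigma|\Pi|$ vertices contains at least a $p$ fraction of the hyperedges.
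\item {\bf NO}: Every set of $\sigma|\Pi|$ vertices contains at most a $0.7p$ fraction of the hyperedges.
\end{itemize}
\end{problem}

We state Khot's PCP in terms of the hypergraph whose vertices are the proof locations and whose hyperedges are the query sets of the verifier.

\begin{theorem}[Quasi-random PCP \cite{Kho06}; see also \cite{AMS11}]\label{thm:khot}
For every $\xi>0$ there is an integer $d$, which may be taken larger than any prescribed constant, with the following property. There is a bounded-error randomized reduction that runs in time $2^{O(n_0^{\xi})}$ and maps a SAT instance of size $n_0$ to a hypergraph with hyperedges of size at most $d$, such that:
\begin{itemize}
\item If the instance is satisfiable, then some set of half the vertices contains at least a $(1-O(1/d))\,2^{-(d-1)}$ fraction of the hyperedges.
\item Otherwise, every set of half the vertices contains at most a $2^{-d}+2^{-20d}$ fraction of the hyperedges.
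\end{itemize}
\end{theorem}

For large $d$ the first fraction is at least $\frac32 2^{-d}$ and the second is at most $0.7\cdot\frac32 2^{-d}$. So Theorem \ref{thm:khot} is a reduction to $(d,\frac12,\frac32 2^{-d})$-\dsh.

\section{The List Graph}\label{sec:list}

\subsection{The construction}

Given a bipartite graph $H=(X,S,E)$ and positive integers $M$ and $T$, we define the \emph{list graph} $\cL(H,M,T)$. Let $Z=X\times\{+1,-1\}$ be the set of \emph{signed items}. A guard watches a signed item if it watches the underlying item. This defines $N(U)$ for $U\subseteq Z$ as well.

{\bf Vertex Set}. The vertex set is $V=Z^M\times S^T$. For $v=(x,s)\in V$, let $-v$ be obtained by flipping the sign of every entry of $x$.

{\bf Compatibility}. Two vertices $(x,s)$ and $(y,s')$ are \emph{compatible}, written $(x,s)\approx(y,s')$, if for every $i\in[M]$ with $x_i\neq y_i$,
\[
\text{some entry of $s$ watches $y_i$}\qquad\text{and}\qquad\text{some entry of $s'$ watches $x_i$.}
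\]
The relation $\approx$ is reflexive and symmetric, and $u\approx v$ implies $-u\approx-v$. In the language of \cite{GL21}, it is the label extended graph of a \sug{} instance with two labels, whose clouds are the pairs $\{v,-v\}$.

\begin{theorem}\label{thm:list}
The list graph $\cL(H,M,T)$ has the following properties.
\begin{itemize}
\item[(i)] {\bf Completeness}: If $H$ has a $(p,q)$-set, then there is a set $V_+\subseteq V$ with
\[
\mu(V_+)\ge\tfrac12\left(1-Tq-e^{-pM}\right)
\]
such that no vertex of $V_+$ is compatible with a vertex of $-V_+$. In particular, $V_+$ and $-V_+$ are disjoint.
\item[(ii)] {\bf Soundness}: Let $\delta\in(0,1)$ and $\lambda=\ln(4T/\delta)$. Suppose that every $U\subseteq X$ with $\mu(U)\ge\delta/(20M)$ satisfies
\begin{equation}\label{eq:expansion}
T\,\mu(N(U))\ge500\lambda^3\left(1+\sqrt{M\mu(U)}\right).
\end{equation}
Then for all $A,B\subseteq V$ with $\mu(A),\mu(B)\ge\delta$, some vertex of $A$ is compatible with some vertex of $B$.
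\end{itemize}
\end{theorem}

\subsection{Completeness}

Let $U$ be a $(p,q)$-set. Call a signed item \emph{true} if its underlying item lies in $U$. Discard a vertex $(x,s)$ if some entry of $s$ lies in $N(U)$, or if no entry of $x$ is true. The discarded vertices have measure at most $Tq+e^{-pM}$. Let $V_+$ consist of the surviving vertices whose first true entry has sign $+1$. The other survivors are exactly $-V_+$, which gives the bound on $\mu(V_+)$.

Suppose that $(x,s)\approx(y,s')$ and that both survive. If $x_i\ne y_i$, then some entry of $s$ watches $y_i$. That entry lies outside $N(U)$, so $y_i$ is not true. By symmetry, $x_i$ is not true either. Hence $x$ and $y$ have the same true entries in the same positions. So the two vertices are both in $V_+$ or both in $-V_+$, which proves part (i).

\subsection{Soundness}

Fix $A$ and $B$ as in part (ii). For $x\in Z^M$ let $A_x=\{s\in S^T:(x,s)\in A\}$, and let $A'=\{x:\mu(A_x)\ge\delta/2\}$. Define $B_y$ and $B'$ in the same way. By averaging, $\mu(A'),\mu(B')\ge\delta/2$. The two lists will be drawn using the next lemma, whose proof is in Section \ref{sec:coupling}.

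\begin{lemma}\label{lem:coupling}
Let $A',B'\subseteq Z^M$ have measure at least $\delta/2$, and let $\lambda\ge\max\{1,\ln(2/\delta)\}$. There is a joint distribution of $x\in A'$ and $y\in B'$ with the following property. Let $u\ge0$. For each $i\in[M]$, let $U_i\subseteq Z$ be a set that is determined by $(x,y_{<i})$ and always has measure at most $u$. Then
\[
\sum_{i=1}^M\Pr\left[y_i\ne x_i\text{ and }y_i\in U_i\right]\le\min\left\{\frac{2Mu}{\delta},\ 4\lambda\left(1+\sqrt{Mu}\right)\right\}.
\]
The same distribution also has this property with the roles of $x$ and $y$ exchanged.
\end{lemma}

Note that $U_i$ may depend on the whole of $x$. We need this because the available guard sequences $A_x$ do.

\paragraph{Parameters of the analysis.} We use
\[
\eta=\frac{\delta}{4T}=e^{-\lambda},\qquad\tau=\frac{\delta}{20M},\qquad K=500\lambda^3,\qquad k_0=\left\lfloor\frac{T}{200\lambda}\right\rfloor.
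\]
We have $\lambda\ge1+\ln T$ and $\lambda\ge\ln(2/\delta)$. Taking $U=X$ in \eqref{eq:expansion} gives $T\ge K$, and so $k_0\ge T/(400\lambda)\ge1$. Inequality \eqref{eq:expansion} also holds for every $U\subseteq Z$ with $\mu(U)\ge\tau$, because forgetting signs preserves $N(U)$ and cannot lower the measure.

\paragraph{Choosing the guards.}
Fix $x\in A'$. For a sequence $\pi$ of at most $T$ guards, let $a(\pi)$ be the fraction of the extensions of $\pi$ to length $T$ that lie in $A_x$. Suppose that $|\pi|\le T/2$ and $0\le k\le k_0$. A block $b\in S^k$ is \emph{safe for $\pi$} if
\[
a(\pi b)\ge a(\pi)-\eta .
\]
Let $U(\pi,k)\subseteq Z$ be the set of signed items that are not watched by any entry of any safe block of length $k$. In particular $U(\pi,0)=Z$. We build the guard sequence for $x$ by the procedure in Figure \ref{fig:guards}.

\begin{figure}[ht]
\begin{mdframed}
{\bf Input}: $x\in A'$ and $y\in B'$.

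Start with the empty sequence $\pi$. For $i=1,\dots,M$, if $y_i\ne x_i$, do the following.
\begin{enumerate}
\item Find the least $k\in\{1,\dots,k_0\}$ with $y_i\notin U(\pi,k)$. If there is none, halt and report \emph{stuck}.
\item Append to $\pi$ the lexicographically first safe block of length $k$ that has an entry watching $y_i$.
\item If now $|\pi|>T/2$, halt and report \emph{overflow}.
\end{enumerate}
If the loop ends without halting, report \emph{success}.
\end{mdframed}
\caption{Choosing the guards of $x$}
\label{fig:guards}
\end{figure}

Each appended block is nonempty and lowers $a(\pi)$ by at most $\eta$, and $|\pi|$ never exceeds $T/2+k_0\le T$. So at all times
\begin{equation}\label{eq:invariant}
a(\pi)\ge\delta/2-T\eta=\delta/4\ge\eta .
\end{equation}
In particular, on success $\pi$ extends to some $s\in A_x$, and every $y_i\neq x_i$ is watched by an entry of $s$.

\begin{claim}\label{cl:small}
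Let $\pi$ be the sequence held at the start of some iteration. Then $\mu(U(\pi,k_0))<\tau$, and for every $0\le k<k_0$,
\begin{equation}\label{eq:scale}
1+\sqrt{M\mu(U(\pi,k))}\le2+\frac{2\lambda T}{K(k+1)} .
\end{equation}
\end{claim}

\begin{proof}
Let $1\le k\le k_0$ and $U=U(\pi,k)$. For a uniform block $b\in S^k$, \eqref{eq:invariant} gives
\[
a(\pi)=\E_b\,a(\pi b)\le\Pr[b\text{ is safe}]+(a(\pi)-\eta).
\]
So at least an $\eta$ fraction of the blocks are safe. A safe block has no entry in $N(U)$. Therefore $(1-\mu(N(U)))^k\ge e^{-\lambda}$, which implies
\[
\mu(N(U))\le\lambda/k .
\]
For $k=k_0$ we get $T\mu(N(U))\le400\lambda^2<K$, so \eqref{eq:expansion} forces $\mu(U)<\tau$.

For the second statement, note that $\mu(N(U))\le2\lambda/(k+1)$, and that this bound holds trivially for $k=0$ too. If $\mu(U)\ge\tau$, then \eqref{eq:expansion} bounds the left side of \eqref{eq:scale} by $2\lambda T/(K(k+1))$. If $\mu(U)<\tau$, then the left side is at most $2$.
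\end{proof}

\begin{claim}\label{cl:success}
If $(x,y)$ is drawn as in Lemma \ref{lem:coupling}, then the procedure succeeds with probability greater than $3/4$.
\end{claim}

\begin{proof}
Let $U_{i,k}=U(\pi,k)$, where $\pi$ is the sequence held at the start of iteration $i$. If the procedure has already halted, let $U_{i,k}=\emptyset$. These sets are determined by $(x,y_{<i})$.

If the procedure gets stuck in iteration $i$, then $y_i\ne x_i$ and $y_i\in U_{i,k_0}$. By Claim \ref{cl:small} and the first bound of Lemma \ref{lem:coupling}, the probability of ever getting stuck is at most $2M\tau/\delta=0.1$.

If iteration $i$ appends a block of length $k^*$, then $y_i\ne x_i$ and $y_i\in U_{i,k}$ for all $0\le k<k^*$. So the final length of $\pi$ satisfies
\[
\E|\pi|\le\sum_{k=0}^{k_0-1}\sum_{i=1}^M\Pr\left[y_i\ne x_i\text{ and }y_i\in U_{i,k}\right].
\]
For each $k$, apply the second bound of Lemma \ref{lem:coupling}, with $u$ chosen so that $1+\sqrt{Mu}$ equals the right side of \eqref{eq:scale}. Since $\sum_{k<k_0}1/(k+1)\le1+\ln T\le\lambda$, we get
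\[
\E|\pi|\le\sum_{k=0}^{k_0-1}4\lambda\left(2+\frac{2\lambda T}{K(k+1)}\right)\le8\lambda k_0+\frac{8\lambda^3T}{K}\le\frac{T}{25}+\frac{8T}{500}=0.056\,T .
\]
By Markov's inequality, an overflow has probability at most $0.112$. The total failure probability is at most $0.212$.
\end{proof}

\subsubsection*{Putting things together}

\begin{proof}[Proof of Theorem \ref{thm:list}(ii)]
Draw $(x,y)$ as in Lemma \ref{lem:coupling}. Run the procedure once as stated, and once with $(x,A)$ and $(y,B)$ exchanged. Claim \ref{cl:success} applies to each run, so there is a pair $(x,y)$ for which both succeed. The first run gives $s\in A_x$ whose entries watch every $y_i\ne x_i$. The second gives $s'\in B_y$ whose entries watch every $x_i\ne y_i$. Thus $(x,s)\in A$ and $(y,s')\in B$ are compatible.
\end{proof}

\subsection{Proof of Lemma \ref{lem:coupling}}\label{sec:coupling}

We use the coordinate-by-coordinate coupling of Marton \cite{Mar86}. Suppose that $x_{<i}$ and $y_{<i}$ have been drawn. Let $P_i$ be the law of the $i$th entry of a uniform element of $A'$ with prefix $x_{<i}$. Let $Q_i$ be the corresponding law for $B'$ and $y_{<i}$. Let $\Delta_i$ be their total variation distance, and write $(\cdot)_+$ for the pointwise positive part.
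\begin{itemize}
\item With probability $1-\Delta_i$, draw $x_i=y_i$ from $\min(P_i,Q_i)/(1-\Delta_i)$.
\item With probability $\Delta_i$, draw $x_i$ from $(P_i-Q_i)_+/\Delta_i$ and, independently, draw $y_i$ from $\nu_i=(Q_i-P_i)_+/\Delta_i$. The two supports are disjoint, so $x_i\ne y_i$.
\end{itemize}
Given the past, $x_i$ has law $P_i$ and $y_i$ has law $Q_i$. Hence $x$ is uniform on $A'$ and $y$ is uniform on $B'$. The construction is symmetric, so it suffices to prove the displayed inequality of the lemma.

\paragraph{Removing the dependence on the future.}
For every $j$, the law of $x_j$ given $(x_{<j},y_{<j})$ depends only on $x_{<j}$. It follows that the law of $x_{>i}$ given $(x_{\le i},y_{\le i})$ depends only on $x_{\le i}$. So $y_i$ and $x_{>i}$ are independent given $(x_{\le i},y_{<i})$. Consequently, given $(x,y_{<i})$ and the event $y_i\ne x_i$, the entry $y_i$ still has law $\nu_i$. With all maxima taken over sets $U\subseteq Z$ of measure at most $u$, we obtain
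\begin{align}
\Pr\left[y_i\ne x_i\text{ and }y_i\in U_i\right]
&=\E\left[\mathbf 1_{y_i\ne x_i}\,\nu_i(U_i)\right]
\le\E\Big[\mathbf 1_{y_i\ne x_i}\max_U\nu_i(U)\Big]\nonumber\\
&=\E\Big[\Delta_i\max_U\nu_i(U)\Big]
=\E\Big[\max_U\big(Q_i(U)-P_i(U)\big)\Big].\label{eq:excess}
\end{align}
Here terms with $\Delta_i=0$ are read as zero. The second equality holds because $\nu_i$ is determined by $(x_{<i},y_{<i})$.

\paragraph{The first bound.}
Let $U_i^*$ maximize $Q_i(U)$. It is a function of $y_{<i}$ alone, and we take it to be empty on prefixes that do not occur in $B'$. A uniform element $y$ of $Z^M$ has $y_i\in U_i^*$ with probability at most $u$. For a uniform element of $B'$, this probability is therefore at most $u/\mu(B')\le2u/\delta$. So \eqref{eq:excess} is at most $\E Q_i(U_i^*)\le2u/\delta$, and we sum over $i$.

\paragraph{The second bound.}
For a distribution $P$ on $Z$, let $h(P)^2=\sum_z\big(\sqrt{P(z)}-\sqrt{\mu(z)}\big)^2$. The triangle inequality in $\ell_2(U)$ gives $\big|\sqrt{P(U)}-\sqrt{\mu(U)}\big|\le h(P)$. Hence, if $\mu(U)\le u$,
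\begin{equation}\label{eq:hellinger}
Q_i(U)\le\mu(U)+2\sqrt u\,h(Q_i)+h(Q_i)^2\qquad\text{and}\qquad P_i(U)\ge\mu(U)-2\sqrt u\,h(P_i).
\end{equation}
The inequality $-\ln w\ge1-w$, applied to $w=\sqrt{\mu(z)/P(z)}$, gives $h(P)^2\le\KL(P\|\mu)$. By the chain rule for relative entropy,
\[
\sum_{i=1}^M\E h(P_i)^2\le\sum_{i=1}^M\E\KL(P_i\|\mu)=\ln\frac1{\mu(A')}\le\lambda .
\]
By Cauchy--Schwarz, $\sum_i\E h(P_i)\le\sqrt{M\lambda}$. The same two bounds hold for the $Q_i$. By \eqref{eq:hellinger}, the sum of \eqref{eq:excess} over $i$ is at most $4\sqrt{Mu\lambda}+\lambda\le4\lambda(1+\sqrt{Mu})$. \qed

\section{\dsh{} to \vc}

This section proves the following theorem and combines it with Theorem \ref{thm:khot}.

\begin{theorem}\label{thm:red}
For every $\e\in(0,1/2)$ there is a constant $C=C(\e)$ such that the following holds for all $d,\sigma,p$. There is a deterministic reduction from $(d,\sigma,p)$-\dsh{} to the gap problem of Theorem \ref{thm:gap} that runs in time $2^{O((\log m)^C)}$ on inputs of size $m$. The implied constant may depend on $\e,d,\sigma,p$.
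\end{theorem}

\subsection{\dsh{} to \bex}

The promise of \dsh{} concerns sets of a single size, whereas expansion concerns sets of all sizes. We bridge this by adding guards which, by the AM--GM inequality, penalize sets of the wrong size.

\begin{theorem}\label{thm:base}
For all $d,\sigma,p$ there are constants $q\in(0,1)$ and $c>0$ with $q<c\sqrt p$ such that $(d,\sigma,p)$-\dsh{} reduces in polynomial time to $(p,q;c,\frac12)$-\bex.
\end{theorem}

\begin{proof}
Let the item set $X$ be the multiset of hyperedges. After repeating every hyperedge the same constant number of times, we may assume that $p|X|$ is an integer. There are three kinds of guards, and guards of the same kind have equal weight.
\begin{itemize}
\item Each item has a private guard that watches only that item. These have total weight $1$.
\item There is one universal guard, of weight $199p/200$.
\item Each vertex in $\Pi$ is a guard that watches the hyperedges containing it. These have total weight $p/(200\sigma)$.
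\end{itemize}
Let $W\ge1+p$ be the total weight. For $U\subseteq X$, let $\phi(U)$ be the fraction of $\Pi$ that lies in the union of the hyperedges of $U$. Every nonempty $U$ satisfies
\begin{equation}\label{eq:weights}
W\mu(N(U))=\mu(U)+\frac{199p}{200}+\frac{p}{200}\cdot\frac{\phi(U)}{\sigma}.
\end{equation}
Set $\gamma=1/(2000d)$, $q=2p/W$ and $c=2\sqrt{p(1+\gamma)}/W$. Then $q<1$ and $q<c\sqrt p$.

{\bf Completeness}. Take exactly $p|X|$ of the hyperedges contained in the promised set of vertices. They form a set $U$ with $\mu(U)=p$ and $\phi(U)\le\sigma$. By \eqref{eq:weights}, $\mu(N(U))\le q$.

{\bf Soundness}. We must show that \eqref{eq:weights} is at least $2\sqrt{p(1+\gamma)\mu(U)}$ for every nonempty $U$.

Suppose first that $\mu(U)\ge0.8p$. The promise gives $\phi(U)>\sigma$, and we claim that $\phi(U)\ge\sigma(1+\frac1{10d})$. If not, choose $\sigma|\Pi|$ vertices uniformly from the union of $U$. Each vertex of the union is omitted with probability at most $\frac1{10d}$, so each hyperedge of $U$ is kept with probability at least $0.9$. Some choice then contains a $0.72p$ fraction of all hyperedges, contrary to the promise. By the claim, \eqref{eq:weights} is at least $\mu(U)+p(1+\gamma)$, and AM--GM finishes this case.

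Suppose now that $\mu(U)=\rho p$ with $0<\rho<0.8$. Then \eqref{eq:weights} is at least $p(\rho+0.995)$. The function $(\rho+0.995)^2/(4\rho)$ is decreasing on $(0,0.8]$, and its value at $0.8$ exceeds $1.006>1+\gamma$. Hence $p(\rho+0.995)\ge2p\sqrt{\rho(1+\gamma)}$, as required.
\end{proof}

\subsection{A small gap to a large gap}

\begin{theorem}\label{thm:amplify}
Let $p,q\in(0,1)$ and $c>0$ satisfy $q<c\sqrt p$, and let $\kappa=1/r$ for a positive integer $r$. Then $(p,q;c,\frac12)$-\bex{} reduces in polynomial time to
\[
(2^{-1-\kappa},2^{-1+\kappa};2^{-\kappa},\kappa)\text{-\bex}.
\]
\end{theorem}

\begin{proof}
Let $\beta=\kappa/8$ and $\delta=\beta^r\le\beta$. For a large integer $t$, put
\[
M=\lceil p^{-t}\ln(1/\delta)\rceil,\qquad T=\lfloor\delta q^{-t}\rfloor,\qquad\lambda=\ln(4T/\delta).
\]
As $t$ grows, $\lambda=O(t)$, while $Tc^t/\sqrt M=\Omega\big((c\sqrt p/q)^t\big)$ grows exponentially. So we can fix a constant $t$ with
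\begin{equation}\label{eq:choose-t}
\frac{Tc^t}{\sqrt M}\ge500\lambda^3\left(1+\sqrt{20/\delta}\right).
\end{equation}
Given $H$, form $\cL(H^t,M,T)$. It has polynomial size because $t$, $M$ and $T$ are constants. Let $V$ be its vertex set. The output graph $H'$ has item set $V$. Its guards are one universal guard of weight $\beta$, and a uniformly weighted copy of $V$ of total weight $1-\beta$. A guard in the copy watches the items compatible with it.

{\bf Completeness}. By Lemma \ref{lem:product}, $H^t$ has a $(p^t,q^t)$-set. Theorem \ref{thm:list}(i) gives a set $V_+$ with $\mu(V_+)\ge\frac12-\delta$ that is watched by no guard in $-V_+$. For $\kappa\in[0,1]$ we have $2^{-\kappa}\le1-\kappa/2$ and $2^{\kappa}\ge1+\kappa/2$. So in $H'$,
\[
\mu(V_+)\ge\tfrac12(1-\kappa/4)\ge2^{-1-\kappa},\qquad
\mu(N(V_+))\le\beta+\tfrac12+\delta\le\tfrac12(1+\kappa/2)\le2^{-1+\kappa}.
\]

{\bf Soundness}. By Lemma \ref{lem:product}, $H^t$ is a $(c^t,\frac12)$-expander. Let $U$ be a set of its items with $M\mu(U)\ge\delta/20$. By \eqref{eq:choose-t},
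\[
T\mu(N(U))\ge\frac{Tc^t}{\sqrt M}\sqrt{M\mu(U)}\ge500\lambda^3\left(\sqrt{M\mu(U)}+1\right).
\]
So Theorem \ref{thm:list}(ii) applies. Now let $A\subseteq V$ be a nonempty set of items of $H'$. If $\mu(A)\ge\delta$, then the vertices compatible with nothing in $A$ have measure less than $\delta$. In this case $\mu(N(A))\ge1-\delta\ge2^{-\kappa}$. If $\mu(A)<\delta$, then the universal guard gives $\mu(N(A))\ge\beta=\delta^{\kappa}\ge\mu(A)^{\kappa}$. In both cases $\mu(N(A))\ge2^{-\kappa}\mu(A)^{\kappa}$.
\end{proof}

\subsection{\bex{} to \vc}

\begin{theorem}\label{thm:final}
Let $r\ge20$ be an integer and $\kappa=1/r$. Let $H$ be an instance of $(2^{-1-\kappa},2^{-1+\kappa};2^{-\kappa},\kappa)$-\bex{} with $m$ vertices. In time $2^{O((\log m)^{r+4})}$ one can construct a simple graph $G$ on $n$ vertices such that, for $\zeta=(\log n)^{-1/2+9/r}$:
\begin{itemize}
\item If $H$ is a YES instance, then $G$ has two disjoint independent sets of size at least $(1/2-\zeta)n$.
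\item If $H$ is a NO instance, then every independent set of $G$ has size at most $\zeta n$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\ell$ be the least power of $4$ that is at least $\max\{\log m,\ell_0\}$, where $\ell_0$ is a sufficiently large constant depending on $r$. Put
\[
R=\ell^{\,r},\qquad t=\log R,\qquad M=R\ell^2,\qquad T=\sqrt R\,\ell^6,\qquad\delta=1/R .
\]
The first four are integers, and $2^{\kappa t}=R^{\kappa}=\ell$.

The vertex set of $G$ is the vertex set $V$ of $\cL(H^t,M,T)$. Distinct vertices $u$ and $v$ are adjacent if $u\approx-v$. This relation is symmetric. Since $T\le M$,
\[
\log n\le(M+T)(1+t\log m)\le2R\ell^2(1+r\ell\log\ell)\le\ell^{\,r+4}.
\]
The graph can be written down in time polynomial in $n$, which gives the running time. The same estimate gives
\begin{equation}\label{eq:zeta}
\zeta\ge\ell^{-(r+4)(1/2-9/r)}=\ell^{-r/2+7+36/r}\ge\frac{\ell^7}{\sqrt R}.
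\end{equation}

{\bf Completeness}. By Lemma \ref{lem:product}, $H^t$ has a $\big(\frac1{R\ell},\frac{\ell}{R}\big)$-set. The set $V_+$ given by Theorem \ref{thm:list}(i) satisfies
\[
\mu(V_+)\ge\frac12\left(1-\frac{\ell^7}{\sqrt R}-e^{-\ell}\right)\ge\frac12-\frac{\ell^7}{\sqrt R}\ge\frac12-\zeta .
\]
If $u,v\in V_+$, then $-v\in-V_+$, and so $u\not\approx-v$. Thus $V_+$ is independent in $G$. The set $-V_+$ is independent for the same reason, has the same size, and is disjoint from $V_+$.

{\bf Soundness}. By Lemma \ref{lem:product}, $H^t$ is a $(1/\ell,\kappa)$-expander. Let $U$ be a set of its items with $\mu(U)\ge\delta/(20M)$. Then $\mu(U)\ge R^{-3}$, and so $\mu(N(U))\ge\ell^{-4}$. Since $\lambda=\ln(4T/\delta)=O(r\log\ell)$ and $\ell\ge\ell_0$,
\[
T\mu(N(U))\ge\sqrt R\,\ell^2=\ell\sqrt M\ge1000\lambda^3\sqrt M\ge500\lambda^3\left(1+\sqrt{M\mu(U)}\right).
\]
So Theorem \ref{thm:list}(ii) applies.

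Let $I\subseteq V$ have size at least $2\lceil\delta n\rceil$, and choose disjoint sets $I_1,I_2\subseteq I$ of measure at least $\delta$. Applied to $I_1$ and $-I_2$, the theorem gives $u\in I_1$ and $v\in I_2$ with $u\approx-v$. These vertices are distinct, so they span an edge inside $I$. As $n\ge2^M\ge2R$, every independent set therefore has size less than $2\delta n+2\le3n/R$. By \eqref{eq:zeta}, this is at most $\zeta n$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:red}, \ref{thm:gap} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Let $r=\max\{20,\lceil9/\e\rceil\}$ and $C=r+4$. Apply Theorems \ref{thm:base}, \ref{thm:amplify} and \ref{thm:final} in turn. The first two steps take polynomial time, so they multiply the logarithm of the instance size by at most a constant. The third gives the required gap, because $9/r\le\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
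Suppose that a randomized polynomial time algorithm solves the gap problem for some $\e$, and let $C=C(\e)$. Fix any $\xi>0$, and apply Theorem \ref{thm:khot} with $\xi/C$ in place of $\xi$. A SAT instance of size $n_0$ becomes an instance of \dsh{} of size $m$, with $\log m=O(n_0^{\xi/C})$. Since $C$ does not depend on $d,\sigma,p$, the reduction of Theorem \ref{thm:red} followed by the assumed algorithm takes time $2^{O(n_0^{\xi})}$. This decides SAT with bounded error. As $\xi$ was arbitrary, Hypothesis \ref{hyp:subexp} fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use Theorem \ref{thm:gap} with $\e/2$ in place of $\e$, so that $\zeta=(\log n)^{-1/2+\e/2}$. Graphs of bounded size can be solved exactly, so we may assume that $(\log n)^{-1/2+\e}\ge6\zeta$. A YES instance has a vertex cover of size at most $(1/2+\zeta)n$. On such an instance, an algorithm with the stated ratio returns a cover of size at most
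\[
(2-6\zeta)(1/2+\zeta)n<(1-\zeta)n .
\]
Every vertex cover of a NO instance has size at least $(1-\zeta)n$. So the algorithm would distinguish the two cases.
\end{proof}

\begin{remark}\label{rem:sse}
Suppose that $(d,\sigma,p)$-\dsh{} is NP-hard for even one choice of constants. Then, by Theorem \ref{thm:red}, all our results hold under the weaker assumption $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$. The Small-Set Expansion Hypothesis \cite{RS10} asserts such hardness for $d=2$ and $p=3\sigma/4$, with $\sigma$ a suitable constant.
\end{remark}

\section{\oct{} and \cnf}

\begin{proof}[Proof of Corollary \ref{cor:oct}]
Use Theorem \ref{thm:gap} with $\e/2$ in place of $\e$. In a YES instance, removing at most $2\zeta n$ vertices leaves a bipartite graph. In a NO instance, an induced bipartite subgraph has at most $2\zeta n$ vertices, so at least $(1-2\zeta)n$ vertices must be removed. For large $n$,
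\[
\frac{1-2\zeta}{2\zeta}\ge\frac14(\log n)^{1/2-\e/2}>(\log 2n)^{1/2-\e}.
\]
This proves the statement for \oct.

For \cnf{} it now suffices to construct a formula on $2n$ variables with the same optimum. For each vertex $v$, take variables $a_v,b_v$ and the clause $a_v\vee b_v$. For each edge $uv$, take the clauses $\neg a_u\vee\neg a_v$ and $\neg b_u\vee\neg b_v$.

Given an odd cycle transversal, let $a$ and $b$ be the indicators of the two sides of the remaining graph. The violated clauses are exactly the vertex clauses of the removed vertices. Conversely, given an assignment, remove one vertex mentioned in each violated clause. Put a remaining vertex $v$ on the first side if $a_v$ is true. Otherwise $b_v$ is true, and we put $v$ on the second side. The clauses of every remaining edge are satisfied, so no such edge lies within a side. Hence the two optima are equal.
\end{proof}

\begin{thebibliography}{ACMM05}
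\small

\bibitem[ACMM05]{ACMM05} A.~Agarwal, M.~Charikar, K.~Makarychev and Y.~Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. In \emph{STOC}, 2005.

\bibitem[AKS11]{AKS11} P.~Austrin, S.~Khot and M.~Safra. Inapproximability of vertex cover and independent set in bounded degree graphs. \emph{Theory of Computing} 7, 2011.

\bibitem[AMS11]{AMS11} C.~Amb\"uhl, M.~Mastrolilli and O.~Svensson. Inapproximability results for maximum edge biclique, minimum linear arrangement, and sparsest cut. \emph{SIAM J. Comput.} 40(2), 2011.

\bibitem[ARV09]{ARV09} S.~Arora, S.~Rao and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56(2), 2009.

\bibitem[BE85]{BE85} R.~Bar-Yehuda and S.~Even. A local-ratio theorem for approximating the weighted vertex cover problem. \emph{Annals of Discrete Mathematics} 25, 1985.

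\bibitem[BK09]{BK09} N.~Bansal and S.~Khot. Optimal long code test with one free bit. In \emph{FOCS}, 2009.

\bibitem[Bon26]{Bon26} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem[CDM17]{CDM17} E.~Chlamt\'a\v{c}, M.~Dinitz and Y.~Makarychev. Minimizing the union: tight approximations for small set bipartite vertex expansion. In \emph{SODA}, 2017.

\bibitem[CMM06]{CMM06} E.~Chlamt\'a\v{c}, K.~Makarychev and Y.~Makarychev. How to play unique games using embeddings. In \emph{FOCS}, 2006.

\bibitem[DS05]{DS05} I.~Dinur and S.~Safra. On the hardness of approximating minimum vertex cover. \emph{Annals of Mathematics} 162(1), 2005.

\bibitem[FR87]{FR87} P.~Frankl and V.~R\"odl. Forbidden intersections. \emph{Trans. Amer. Math. Soc.} 300(1), 1987.

\bibitem[GL21]{GL21} S.~Ghoshal and A.~Louis. Approximation algorithms and hardness for Strong Unique Games. In \emph{SODA}, 2021. Preprint on arXiv, May 2020.

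\bibitem[Hal02]{Hal02} E.~Halperin. Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs. \emph{SIAM J. Comput.} 31(5), 2002.

\bibitem[H{\aa}s01]{Has01} J.~H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM} 48(4), 2001.

\bibitem[HMM08]{HMM08} H.~Hatami, A.~Magen and E.~Markakis. Integrality gaps of semidefinite programs for vertex cover and relations to $\ell_1$ embeddability of negative type metrics. \emph{SIAM J. Discrete Math.} 23(1), 2008.

\bibitem[HS26]{HS26} I.~M.~Hair and A.~Sahai. Deterministic hardness of approximation for SVP in all finite $\ell_p$ norms. arXiv:2604.01451, 2026.

\bibitem[Kar09]{Kar09} G.~Karakostas. A better approximation ratio for the vertex cover problem. \emph{ACM Trans. Algorithms} 5(4), 2009. Preliminary version in \emph{ICALP}, 2005.

\bibitem[Kar72]{Karp72} R.~M.~Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}, 1972.

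\bibitem[Kho06]{Kho06} S.~Khot. Ruling out PTAS for graph min-bisection, dense $k$-subgraph, and bipartite clique. \emph{SIAM J. Comput.} 36(4), 2006.

\bibitem[KMS23]{KMS23} S.~Khot, D.~Minzer and M.~Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. \emph{Annals of Mathematics} 198(1), 2023.

\bibitem[KR08]{KR08} S.~Khot and O.~Regev. Vertex cover might be hard to approximate to within $2-\e$. \emph{J. Comput. Syst. Sci.} 74(3), 2008.

\bibitem[KS16]{KS16} S.~Khot and R.~Saket. Hardness of bipartite expansion. In \emph{ESA}, 2016.

\bibitem[LM16]{LM16} A.~Louis and Y.~Makarychev. Approximation algorithms for hypergraph small-set expansion and small-set vertex expansion. \emph{Theory of Computing} 12, 2016.

\bibitem[LRV13]{LRV13} A.~Louis, P.~Raghavendra and S.~Vempala. The complexity of approximating vertex expansion. In \emph{FOCS}, 2013.

\bibitem[Man18]{Man18} P.~Manurangsi. Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the Small Set Expansion Hypothesis. \emph{Algorithms} 11(1), 2018.

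\bibitem[Mar86]{Mar86} K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory} 32(3), 1986.

\bibitem[MS85]{MS85} B.~Monien and E.~Speckenmeyer. Ramsey numbers and an approximation algorithm for the vertex cover problem. \emph{Acta Informatica} 22, 1985.

\bibitem[OAI26a]{OAI26a} OpenAI. The factor-two hardness threshold for Vertex Cover. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. The Unique Games Theorem. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[OAI26c]{OAI26c} OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[RS10]{RS10} P.~Raghavendra and D.~Steurer. Graph expansion and the Unique Games Conjecture. In \emph{STOC}, 2010.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:product}}\label{app:product}

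The first statement holds because $N(U^t)=N(U)^t$.

For the second, we pass from sets to functions by the layer-cake argument that is standard for deriving Sobolev inequalities from isoperimetric ones. Let $g:X\to\mathbb R_{\ge0}$. Write $x\sim s$ if $s$ watches $x$, and let a maximum over the empty set be $0$. With norms taken with respect to $\mu$,
\begin{equation}\label{eq:layer}
\E_{s\in S}\ \max_{x\sim s}g(x)=\int_0^\infty\mu\big(N(\{g>w\})\big)\,dw\ge c\int_0^\infty\big\|\mathbf 1_{g>w}\big\|_{1/\kappa}\,dw\ge c\,\|g\|_{1/\kappa}.
\end{equation}
The last step is the triangle inequality, which is valid because $1/\kappa\ge1$.

We now use induction on $t$; the case $t=1$ is the assumption. For $U\subseteq X^t$ and $x\in X$, let $U_x=\{x'\in X^{t-1}:(x,x')\in U\}$. If $x\sim s$, then $N(U)$ contains $\{s\}\times N(U_x)$. By the induction hypothesis, and by \eqref{eq:layer} with $g(x)=\mu(U_x)^{\kappa}$,
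\[
\mu(N(U))\ge\E_{s\in S}\ \max_{x\sim s}\mu(N(U_x))\ge c^{t-1}\E_{s\in S}\ \max_{x\sim s}\mu(U_x)^{\kappa}\ge c^t\Big(\E_{x\in X}\mu(U_x)\Big)^{\kappa}=c^t\mu(U)^{\kappa}.
\]
This completes the induction. \qed

\end{document}
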